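\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FN}{\mathbf{FullNbrHood}}
\newcommand{\DEG}{\mathbf{Degree}}
\newcommand{\NBR}{\mathbf{Nbr}}
\newcommand{\PAIR}{\mathbf{Pair}}
\newcommand{\RE}{\mathbf{RandEdge}}
\newcommand{\Note}[1]{\State $\triangleright$ \emph{\small #1}}

\title{Estimating the Maximum Matching of a Graph from Few Neighborhoods:\\
Strongly Sublinear Time at Every Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
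\maketitle

\begin{abstract}
\noindent
We consider the problem of estimating, to within $\eps n$, the size $\mu$ of a maximum matching in a graph with $n$ vertices and $m$ edges. Sublinear algorithms are known at the two ends of the density range: for very small degrees [Yoshida--Yamamoto--Ito, SICOMP 2012] and for graphs with nearly $n^2$ edges [Bhattacharya--Kiss--Saranurak, FOCS 2023]. In between, for example at $m=n^{3/2}$, no algorithm polynomially faster than reading the graph was known.

\smallskip\noindent
We close this gap by way of structural queries. For every $\eps>0$ there is a $\delta>0$ such that the neighborhoods of $O(n^{1-\delta})$ adaptively chosen vertices suffice, in every graph, even with edge weights in $[0,1]$. With only degree and neighbor queries, the algorithm runs in time $O((m+n)/n^{\delta})$. It also gives local access to a near-optimal matching, and a multiplicative $(1\pm\eps)$-approximation in time $\Ot((m+n)/\mu^{\delta})$. At every polynomial density, the exponent $\delta$ must tend to zero with $\eps$.

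\smallskip\noindent
If a factor of two is allowed in addition to the error $\eps n$, we show that $\widetilde\Theta(\sqrt n)$ neighborhoods are necessary and sufficient.
\end{abstract}

\section{Introduction}

The average degree and the size of a maximum matching are two of the most studied parameters in sublinear graph algorithms. Let $G=(V,E)$ have $n$ vertices, $m$ edges, average degree $d$, maximum degree $\Delta$ and matching number $\mu$. The average degree can be estimated on every graph without isolated vertices in about $\sqrt n$ queries~\cite{Fei06,GR08}. Beretta, Chakrabarty and Seshadhri~\cite{BCS26} (BCS below) showed that \emph{structural queries}, combined with random edges, do better. Their strongest query returns the full neighborhood of a vertex, and with it the complexity falls to $\widetilde\Theta(n^{1/5})$. They suggest that structural queries should help with other problems as well.

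Much less is known about estimating $\mu$ to arbitrary accuracy. Yoshida, Yamamoto and Ito~\cite{YYI12} (YYI) achieve error $\eps n$ in time $\Delta^{O(1/\eps^2)}$. For bipartite graphs, Cohen and Roghani~\cite{CR26} recently reached $\Delta^{O(1/\eps)}$ queries, which is optimal as a function of $\Delta$~\cite{BRR23b}. These bounds say nothing once $\Delta=n^{0.01}$ and $\eps$ is a small constant. At the other extreme, Bhattacharya, Kiss and Saranurak~\cite{BKS23} (BKS) use $n^{2-\Omega_\eps(1)}$ pair queries. A bound on the number of pairs does not limit the number of vertices involved, so it does not improve on the trivial $n$ neighborhood queries. This is our first question.

\begin{center}
\emph{Can the matching number of every graph be estimated to arbitrary accuracy\\ from the neighborhoods of a polynomially small fraction of its vertices?}
\end{center}

\noindent
We prove that it can: $O(n^{1-\delta})$ neighborhoods are enough, where $\delta>0$ depends only on $\eps$ (Theorem~\ref{thm:full}).

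This also resolves a question that does not mention structural queries. The YYI bound is below $m$ only for very sparse graphs, and the BKS bound is below $m$ only for very dense ones. On a $\sqrt n$-regular graph, both are worse than computing a near-maximum matching in linear time~\cite{DP14}. To our knowledge, the sublinear algorithms available at such densities stop at a ratio of about $2/3$~\cite{BRR23a,BKS23a}.

\begin{center}
\emph{Using only degree and neighbor queries, can the matching number be estimated\\ to arbitrary accuracy in strongly sublinear time \underline{at every density}?}
\end{center}

\noindent
We give an algorithm that runs in time $O((m+n)/n^\delta)$ on all graphs, and we show that this is the right form of bound at every polynomial density (Theorem~\ref{thm:base}).

\subsection{Model and formal statements of our results}

The input is a simple graph on a known vertex set, with edge weights $w(e)\in[0,1]$. We write $\nu(G)$ for the maximum weight of a matching, so $\nu=\mu$ for unit weights. A query that reveals an edge also reveals its weight.

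\begin{itemize}\setlength\itemsep{0em}
\item \emph{Base model.} $\DEG(v)$ returns the degree of $v$, and $\NBR(v,i)$ returns its $i$th neighbor.
\item \emph{Pair queries.} $\PAIR(u,v)$ reports whether $uv$ is an edge.
\item \emph{Full neighborhood access.} $\FN(v)$ returns the adjacency list of $v$ as one query.
\item \emph{Random edges.} $\RE()$ returns a uniform edge. Our algorithms do not use this query, and our lower bounds allow it.
\end{itemize}

\noindent
Our algorithms read adjacency lists in full. The random neighbor queries of BCS can therefore replace $\NBR$ at a logarithmic overhead. All estimates are correct with probability at least $0.99$, and resource bounds are in expectation. The notation $O_\eps$ hides factors depending only on $\eps$, and $\Ot$ hides factors polylogarithmic in $n$.

\medskip\noindent
\textbf{Estimates of arbitrary accuracy.}

\begin{theorem}\label{thm:full}
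In the full neighborhood access model, the following hold.

\noindent
(a) For every $\eps\in(0,1)$ there are $\delta=2^{-O(1/\eps^3)}$ and an algorithm that estimates $\nu(G)$ to within $\eps n$ using $O_\eps(n^{1-\delta})$ queries.

\noindent
(b) For every $\zeta>0$ there is an $\eps>0$ such that estimating $\mu(G)$ to within $\eps n$ needs $\Omega(n^{1-\zeta})$ queries.
\end{theorem}

\begin{theorem}\label{thm:base}
In the base model, the following hold.

\noindent
(a) For every $\eps\in(0,1)$ there are $\delta=2^{-O(1/\eps^3)}$ and an algorithm that estimates $\nu(G)$ to within $\eps n$ in time $O_\eps((m+n)/n^{\delta})$. It does not need to know $m$.

\noindent
(b) For all $a\in(0,1]$ and $\zeta>0$ there is an $\eps>0$ such that estimating $\mu(G)$ to within $\eps n$ needs $\Omega(m/n^{\zeta})$ queries on graphs with $m=\Theta(n^{1+a})$ and $\Delta=O(n^a)$.
\end{theorem}

\noindent
The algorithms are our main contribution. The two lower bounds are reductions from the dense instances of Behnezhad, Roghani and Rubinstein~\cite{BRR24} (BRR).

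The algorithms produce more than a number. They fix a near-optimal matching and report the mate of any given vertex after looking at $O_\eps(n^\gamma)$ neighborhoods, where $\gamma>0$ can be made arbitrarily small by shrinking $\delta$ (Theorem~\ref{thm:oracle}). Simulating a neighborhood by $n$ pair queries recovers the bound of BKS. Table~\ref{tab:results} compares the bounds.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}\hline
Model & Previous upper bound & Our upper bound & Lower bound\\ \hline\hline
Base, $m=\Theta(n^{1+a})$ & $\min(m,\Delta^{O(1/\eps^2)})$ & $m/n^{\delta}$ & $m/n^{\zeta}$\\ \hline
Pair queries only & $n^{2-\Omega_\eps(1)}$ \cite{BKS23} & $n^{2-\delta}$ & $n^{2-\zeta}$ \cite{ABRR25}\\ \hline
Full neighborhood & $\min(n,\Delta^{O(1/\eps^2)})$ & $n^{1-\delta}$ & $n^{1-\zeta}$\\ \hline
\end{tabular}
\caption{\small\emph{Estimating $\mu$ to within $\eps n$ in general graphs, for fixed small $\eps$. Both $\delta$ and $\zeta$ are positive and tend to zero with $\eps$. Their rates do not match.}}
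\label{tab:results}
\end{table}

\noindent
\textbf{Multiplicative estimates.} Here the saving has to depend on $\mu$, because a single hidden edge matters when $\mu$ is constant.

\begin{theorem}\label{thm:mult}
For every $\eps\in(0,1)$ there is a $\delta=2^{-O(1/\eps^6)}$ such that the following holds for unweighted graphs with $\mu\ge1$. A $(1\pm\eps)$-approximation to $\mu$ can be computed in time $\Ot_\eps((m+n)/\mu^\delta)$ in the base model, or with $\Ot_\eps(n/\mu^\delta)$ full neighborhood queries.
\end{theorem}

\noindent
\textbf{Constant factors.} In the base model, even a constant factor estimate takes $\Omega(n)$ queries in the worst case~\cite{PR07}. Structural queries give a quadratic improvement, and no more.

\begin{theorem}\label{thm:sqrt}
In the full neighborhood access model, the following hold.

\noindent
(a) With $O(\eps^{-2}\sqrt n\log n)$ queries one can compute $\widehat\mu$ with $\mu/2-\eps n\le\widehat\mu\le\mu+\eps n$.

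\noindent
(b) For every fixed $\alpha\in(0,1/100]$, distinguishing $\mu\ge n/20$ from $\mu\le2\alpha n$ needs $\Omega(\sqrt n)$ queries.
\end{theorem}

\subsection{Main ideas}

We treat $\eps$ as a constant in this overview.

\medskip\noindent
\textbf{Prices on demand.} The algorithm keeps a price $y(v)$ on each vertex. An edge $uv$ is \emph{violated} if its weight is noticeably larger than $y(u)+y(v)$. We run a constant number of gradient steps on the prices, and each step needs a constant factor approximation to the largest matching of violated edges. As in BKS, the state is never written down in full. A price is computed on demand, by recursion into earlier steps, at a cost of some number $q$ of neighborhoods.

The difficulty is finding the violated edges. The list of $v$ may be very long and contain just one of them. We cannot afford to compute the price of every entry.

\medskip\noindent
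\textbf{Following all possible prices at once.} We compute the prices of $pn$ random vertices and run the random greedy independent set process on them: a sampled vertex that is still alive kills its neighbors across violated edges. We do not know the price of an unsampled vertex $u$. However, the lists of the samples tell us when $u$ \emph{would} die if its price were $a$. So we record a lifetime for every \emph{copy} $(u,a)$.

Now give each edge a random time stamp, and keep a violated edge if both its ends are alive at that time. The kept edges contain a constant fraction of the largest violated matching. Moreover, a copy with many living neighbors dies soon. Hence every copy has at most $1/p$ kept edges in expectation, \emph{whether or not its price is the true one}. Counting these edges from their other end shows that an average vertex $v$ has only $O(1/p)$ neighbors whose edge could be kept under any price at all. These candidates can be read off the list of $v$, and only their prices need to be computed.

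A price in the next step then costs $O(q/p^4)$, while the sample costs $pnq$. Taking $p=1/(qn^\delta)$ keeps the latter at $n^{1-\delta}$ and multiplies the exponent of $qn^\delta$ by five in each step.

\medskip\noindent
\textbf{Odd sets.} Vertex prices alone do not certify optimality in a non-bipartite graph, but they nearly do once $O(n)$ exceptional edges are set aside. We cannot identify those edges. Instead, we move every edge we find into a bounded-degree graph $H$ and never look for it again. Each exceptional edge then disturbs the descent at most once, and at the end $H$ contains a near-optimal matching.

\medskip\noindent
\textbf{From neighborhoods to running time.} Ignoring the $\eps n$ vertices of largest degree costs at most $\eps n$. Every remaining list has length $O(d)$, so $n^{1-\delta}$ lists take time $O((d+1)n^{1-\delta})$ to read.

\subsection{Further related work}

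\emph{Sublinear matching.} The subject began with Parnas and Ron~\cite{PR07} and Nguyen and Onak~\cite{NO08}. Behnezhad~\cite{Beh21} obtained a factor two, with additive error $\eps n$, in time $\Ot_\eps(d+1)$. The closest work to ours is BKS. From them we take the plan of stacking a constant number of matching oracles, each with its own preprocessing and a larger query exponent than the last. BRR remark that the BKS bound $n^{2-\Omega_\eps(1)}$ is believed to extend to adjacency lists; Theorem~\ref{thm:base} contains that statement as a special case. BKS improve their matching along augmenting paths, following McGregor~\cite{McG05}. We use online gradient descent~\cite{Zin03} on the dual, in the spirit of the streaming algorithms of Ahn and Guha~\cite{AG13}.

\smallskip\noindent
\emph{Random greedy independent sets.} Veldt~\cite{Vel24} showed that the killed vertices form a $2$-approximate vertex cover in expectation. Assadi, Behnezhad, Konrad, Naidu and Sundaresan~\cite{ABKNS25} extracted a constant factor matching from the process, and McGregor~\cite{McG26} simplified their argument. Claim~\ref{clm:large} is a variant of these results. What we add is running the process on copies, and the resulting bound on candidates (Claim~\ref{clm:cand}).

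\smallskip\noindent
\emph{Structural queries.} Full neighborhood access was studied for counting problems in~\cite{DKS14,TT22,BCS26}. Azarmehr et al.~\cite{ABC26} approximate $\mu$ within a factor $1.5+\eps$ using polylogarithmically many queries to a stronger oracle that acts on subsets of vertices.

\smallskip\noindent
\emph{Optimal transport.} Beretta and Rubinstein~\cite{BR24} estimate the earth mover's distance to within $\eps$ in time $n^{2-\Omega_\eps(1)}$, for costs $c\in[0,1]$. For two uniform distributions on $n$ points each, Theorem~\ref{thm:full} with weights $1-c$ shows that $O_\eps(n^{1-\delta})$ rows and columns of the cost matrix suffice.

\subsection{Explicit questions for future work}

Our exponent is exponentially small because it is multiplied by a constant in every step.

\begin{question}
Do Theorems~\ref{thm:full}(a) and~\ref{thm:base}(a) hold with $\delta$ polynomial in $\eps$?
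\end{question}

\noindent
The lower bound of Theorem~\ref{thm:base}(b) does not cover pair queries or the additive queries of BCS.

\begin{question}
How much do those queries help at intermediate densities?
\end{question}

\section{Preliminaries}

We assume that $1/\eps$ is an integer and is at least $2$. For $y\in[0,1]^V$, let $|y|=\sum_v y(v)$. The \emph{gain} of an edge is
\[
g_y(uv)=w(uv)-y(u)-y(v)\le1 .
\]
Weights and gains of edge sets are sums over their edges. For a matching $M$, the vector $\one_M\in\{0,1\}^V$ indicates the matched vertices. An \emph{oracle} for $M$ takes a vertex and returns the edge of $M$ at that vertex, if there is one. Random values attached to edges or vertex sets are drawn on first use and stored, so all answers refer to the same matching. Arithmetic on weights and random values has unit cost.

\begin{fact}[Edmonds~\cite{Edm65}; see {\cite[Chs.~25--26]{Sch03}}]\label{fact:edm}
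For every weighted graph $H$ there are numbers $y(v)\ge0$, a laminar family of odd vertex sets $S$, and numbers $z_S\ge0$, such that $g_y(e)\le\sum_{S\supseteq e}z_S$ for all edges $e$ and
$|y|+\sum_S z_S(|S|-1)/2=\nu(H)$.
\end{fact}

\noindent
It is standard that large odd sets can be dropped at a small loss. We need the following form.

\begin{lemma}\label{lem:dual}
Let $H$ be a graph on $V$ with weights in $[0,1]$. There are $y^*\in[0,1]^V$ and a set $E^*$ of at most $n/(2\eps)$ edges such that
\begin{enumerate}\setlength\itemsep{0em}
\item[(a)] $g_{y^*}(e)\le0$ for every edge $e$ of $H$ outside $E^*$;
\item[(b)] $|y^*|+g_{y^*}(N)\le\nu(H)+\eps n$ for every matching $N$ of $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $y,z$ from Fact~\ref{fact:edm}. Call a set of the family small if $|S|\le1/\eps$, and large otherwise. Let $E^*$ consist of the edges inside small sets. The maximal small sets are disjoint, so $|E^*|\le n/(2\eps)$. Put
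\[
y^*(v)=\min\Big(1,\;y(v)+\tfrac12\sum_{\text{large }S\ni v}z_S\Big).
\]
Every edge satisfies $g_{y^*}(e)\le\sum_{\text{small }S\supseteq e}z_S$. Indeed, if an endpoint has price $1$ then the gain is at most $0$, and otherwise this follows from Fact~\ref{fact:edm}. This gives (a). A matching has at most $(|S|-1)/2$ edges inside $S$, so
\[
|y^*|+g_{y^*}(N)\le\nu(H)+\sum_{\text{large }S}z_S/2 .
\]
Large sets have $\eps(|S|-1)\ge1$, so the last sum is at most $\eps\nu(H)\le\eps n$.
\end{proof}

\subsection{Subroutines}

The \emph{random greedy matching} scans the edges in uniformly random order and takes each edge whose ends are still free. The \emph{recursive test} decides whether an edge $e$ is taken. It calls itself on the earlier edges adjacent to $e$, in order. It rejects as soon as one of them is accepted, and accepts if none is.

\begin{fact}\label{fact:greedy}
Consider a graph with $n$ vertices and at least one edge.

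\noindent
(a) \emph{(YYI~\cite{YYI12}, applied to the line graph.)} If all degrees are at most $D$, the recursive test on a uniformly random edge makes at most $D$ calls in expectation.

\noindent
(b) \emph{(Behnezhad~\cite{Beh21}.)} If the average degree is $\bar d$, one can decide whether a uniformly random vertex is covered by the random greedy matching by reading $O(1+\bar d\log n)$ adjacency lists in expectation.
\end{fact}

\noindent
The next lemma is the local improvement method of Nguyen and Onak~\cite{NO08}. Appendix~\ref{app:local} proves it in the form we use.

\begin{lemma}\label{lem:local}
Let $H$ be an $n$-vertex graph with degrees at most $R$ and edge weights at most $1$, possibly negative. There is a random matching of expected weight at least $\nu(H)-\eps n$ whose oracle reads $O_{R,\eps}(1)$ adjacency lists of $H$ per query and takes time $\Ot_{R,\eps}(1)$.
\end{lemma}

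\section{Estimating the maximum matching to arbitrary accuracy}

\subsection{Matching the violated edges when prices are expensive}\label{sec:kernel}

Fix a finite set $\Sigma\subset[0,1]$, prices $y:V\to\Sigma$, and a set $H\subseteq E$ of excluded edges. Let
\[
F=\{e\in E\setminus H: g_y(e)>\eps\}.
\]
A \emph{probe} of $v$ returns $y(v)$, the edges of $H$ at $v$, and, if $y(v)<1$, the adjacency list of $v$ in $G$. It does not return the prices of the neighbors.

\begin{lemma}\label{lem:kernel}
Let $1\le s\le n$ be an integer and $p=s/n$. With $s$ probes we can build an oracle for a random matching $M\subseteq F$ such that
\[
34\,\Ex|M|\ge\mu(F)-\eps n .
\]
A query makes $O(|\Sigma|^4\eps^{-5}p^{-4})$ probes in the worst case. The additional time is $\Ot(|\Sigma|)$ for each probe and for each list entry returned.
\end{lemma}

A \emph{copy} is a pair $(u,a)\in V\times\Sigma$. Its neighborhood is the set of vertices
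\[
\Gamma(u,a)=\{v\in V:\ uv\in E\setminus H,\ \ w(uv)-a-y(v)>\eps\}.
\]
We identify a vertex $u$ with its true copy $(u,y(u))$, so that $\Gamma(u)$ is its neighborhood in $F$. One probe of $v$ determines all copies $c$ with $v\in\Gamma(c)$. If $y(v)=1$, there are none.

\begin{algorithm}[h]
\caption{\textsc{Lifetimes}$(s)$}\label{alg:life}
\begin{algorithmic}[1]
\Note{Makes $s$ probes. Only the killed copies are stored.}
\State Initially every copy $c$ is alive and has $\tau(c)=s$.
\For{$i=1,\dots,s$}
\State Draw $z_i\in V$ uniformly and independently, and probe it.
\If{the true copy of $z_i$ is alive}
\State Kill every living copy $c$ with $z_i\in\Gamma(c)$, and set $\tau(c)\gets i$.
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

The preprocessing is Algorithm~\ref{alg:life}. A copy $c$ is alive at the start of step $i$ exactly when $i\le\tau(c)$. Define its \emph{load} by
\[
L(c)=\frac1n\sum_{v\in\Gamma(c)}\min(\tau(c),\tau(v)).
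\]

\begin{claim}\label{clm:load}
Every copy $c$ satisfies $\Ex[L(c)]=\Pr[c\text{ is killed}]$ and $\Ex[L(c)^2]\le2\Pr[c\text{ is killed}]$.
\end{claim}
\begin{proof}
Let $h_i$ be the probability, given $z_1,\dots,z_{i-1}$, that $c$ is killed in step $i$. Then
\[
h_i=\frac1n\,\big|\{v\in\Gamma(c):\ i\le\min(\tau(c),\tau(v))\}\big| ,
\]
and so $L(c)=\sum_ih_i$. Since $c$ is killed at most once, the first statement follows. For the same reason, $\Ex[\sum_{j\ge i}h_j\mid z_1,\dots,z_{i-1}]\le1$. As $h_i$ is determined by $z_1,\dots,z_{i-1}$,
\[
\Ex[L(c)^2]\le2\sum_i\Ex\Big[h_i\sum_{j\ge i}h_j\Big]\le2\sum_i\Ex[h_i].\qedhere
\]
\end{proof}

Let $Z$ be the set of vertices whose true copies are killed. For $uv\in F$ put
\begin{equation}\label{eq:x}
x_{uv}=\min(\tau(u),\tau(v))/n\le p .
\end{equation}
The values $x_e$ at a vertex $u$ sum to $L(u)$. Claim~\ref{clm:load} therefore gives
\begin{equation}\label{eq:moments}
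\Ex\sum_{e\in F}x_e=\tfrac12\Ex|Z|,\qquad \Ex\sum_{u\in V}L(u)^2\le2\,\Ex|Z| .
\end{equation}
Give each edge $e$ of $G$ an independent uniform time stamp $\sigma_e\in\{1,\dots,s\}$, and let
\[
K=\{uv\in F:\ \sigma_{uv}\le\min(\tau(u),\tau(v))\}.
\]

\begin{claim}\label{clm:large}
$17\,\Ex[\mu(K)]\ge\mu(F)$.
\end{claim}
\begin{proof}
Retain each edge of $K$ independently with probability $p/4$. Given the samples $z_i$, the edges $e\in F$ are then retained independently with probabilities $x_e/4$. By~\eqref{eq:moments}, the expected number of retained edges is $\Ex|Z|/8$. The expected number of adjacent pairs of retained edges is at most $\frac1{32}\Ex\sum_uL(u)^2\le\Ex|Z|/16$. Deleting one edge of each such pair leaves a matching, so $\Ex[\mu(K)]\ge\Ex|Z|/16$.

On the other hand, $K$ contains every edge of $F$ that avoids $Z$, because both ends of such an edge have lifetime $s$. Hence $\mu(F)\le|Z|+\mu(K)$. Take expectations.
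\end{proof}

Call $u$ a \emph{candidate} for $v$ if there is an $a\in\Sigma$ with
\[
v\in\Gamma(u,a)\quad\text{and}\quad\sigma_{uv}\le\min(\tau(u,a),\tau(v)).
\]
Every neighbor of $v$ in $K$ is a candidate, as we see by taking $a=y(u)$. All candidates for $v$ can be listed from one probe of $v$, the stored lifetimes and the time stamps.

\begin{claim}\label{clm:cand}
The expected number of pairs $(u,v)$ with $u$ a candidate for $v$ is at most $|\Sigma|n/p$.
\end{claim}
\begin{proof}
A union bound over $a$, followed by Claim~\ref{clm:load}, bounds this number by
\[
\sum_{c\in V\times\Sigma}\ \sum_{v\in\Gamma(c)}\frac{\Ex[\min(\tau(c),\tau(v))]}{s}
=\frac1p\sum_{c}\Ex[L(c)]\le\frac{|\Sigma|n}{p}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Let $\xi=\eps/34$ and $D=\lceil|\Sigma|/(\xi p)\rceil$. A vertex is \emph{crowded} if it has more than $D$ candidates. By Claim~\ref{clm:cand}, at most $\xi n$ vertices are crowded in expectation. Let $K'$ be $K$ without the edges at crowded vertices. Its degrees are at most $D$, and $\Ex[\mu(K')]\ge\mu(F)/17-\xi n$ by Claim~\ref{clm:large}.

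The edges of $K'$ at $v$ can be listed with at most $D+1$ probes. First probe $v$, and stop if it is crowded. Otherwise probe each candidate $u$. This reveals whether $uv\in K$ and whether $u$ is crowded.

Take the random greedy matching of $K'$, which has size at least $\mu(K')/2$. To get a worst-case query bound we truncate its test, as in~\cite{LRY17,BKS23}. Let $M$ consist of the edges that the recursive test accepts within $D^2/\xi$ calls. This is a subset of the greedy matching, and it does not depend on the order of the queries.

By Fact~\ref{fact:greedy}(a), the tests of all edges of $K'$ together make at most $nD^2/2$ calls in expectation. So at most $\xi n/2$ tests exceed the limit in expectation, and
\[
\Ex|M|\ge\frac12\Big(\frac{\mu(F)}{17}-\xi n\Big)-\frac{\xi n}2=\frac{\mu(F)-\eps n}{34}.
\]
A query at $v$ runs at most $D$ truncated tests. Each call in a test lists the edges of $K'$ at two vertices. The total is $O(D^4/\xi)$ probes. Apart from sorting these short lists, the only other work is $O(|\Sigma|)$ dictionary operations per probe and per list entry.
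\end{proof}

\subsection{The full algorithm}

For the base model, we allow a set $X\subseteq V$ of vertices whose lists must not be read. To \emph{visit} $v$ is to test whether $v\in X$ and, if not, to read its adjacency list.

\begin{theorem}\label{thm:oracle}
Let $\gamma\in(0,1]$, $R=102/\eps^3$ and $\delta=\gamma5^{-R}$. With $O_\eps(n^{1-\delta})$ visits, Algorithm~\ref{alg:main} builds an oracle for a random matching $N$ of $G$ such that
\[
\Ex[w(N)]\ge\nu(G)-|X|-6\eps n .
\]
A query makes $O_\eps(n^\gamma)$ visits. Both bounds on visits hold in the worst case. The running time is $\Ot_\eps(1)$ per visit and per list entry read.
\end{theorem}

\begin{algorithm}[h]
\caption{\textsc{MatchingOracle}$(\eps,\gamma,X)$}\label{alg:main}
\begin{algorithmic}[1]
\Note{Only the calls to \textsc{Lifetimes} are executed in advance. Everything else is evaluated on demand.}
\State $C\gets68/\eps$; \ $\eta\gets\eps^2/136$; \ $\Sigma\gets\{0,\eta,2\eta,\dots,1\}$.
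\State Let $y_0$ be the indicator of $X$, and let $H_0=\emptyset$.
\For{$t=0,\dots,R-1$, with fresh randomness,}
\State Let $F_t=\{e\in E\setminus H_t:g_{y_t}(e)>\eps\}$.
\State Let $M_t\subseteq F_t$ be given by Lemma~\ref{lem:kernel} with $s=\lceil n^{1-5^t\delta}\rceil$.
\State Let $N_t\subseteq H_t$ be given by Lemma~\ref{lem:local} with the weights $g_{y_t}$.
\State Let $\nabla_t=\one-\one_{N_t}-C\,\one_{M_t}$.
\State Let $y_{t+1}$ be $1$ on $X$, and $y_t-\eta\nabla_t$ clipped to $[0,1]$ elsewhere.
\State Let $H_{t+1}=H_t\cup M_t$.
\EndFor
\State \Return the oracle for $N\subseteq H_R$ given by Lemma~\ref{lem:local} with the weights $w$.
\end{algorithmic}
\end{algorithm}

\begin{proof}
Since $C$ and $1/\eta$ are integers, all prices lie in $\Sigma$. The matchings $M_t$ are pairwise edge-disjoint, and each $H_t$ has degrees at most $R$.

\smallskip\noindent
\emph{Time.} Let $q_t$ be the worst-case number of visits needed for a probe with respect to $(y_t,H_t)$. Vertices of $X$ always have price $1$, so their lists are never needed. We have $q_0=1$. A probe for round $t+1$ takes one visit, one probe for round $t$, and one query to each of $M_t$ and $N_t$. By Lemmas~\ref{lem:kernel} and~\ref{lem:local},
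\[
q_{t+1}=O_\eps\big(n^{4\cdot5^t\delta}q_t\big),\qquad\text{and hence}\qquad q_t=O_\eps\big(n^{(5^t-1)\delta}\big).
\]
The preprocessing of round $t$ makes $\lceil n^{1-5^t\delta}\rceil q_t=O_\eps(n^{1-\delta})$ visits. A query to $N$ makes $O_\eps(q_R)=O_\eps(n^\gamma)$ visits. The running time follows from the same two lemmas.

\smallskip\noindent
\emph{Correctness.} Consider the affine functions
\[
\Phi_t(y)=|y|+g_y(N_t)+C\,g_y(M_t).
\]
The gradient of $\Phi_t$ is $\nabla_t$, and $\|\nabla_t\|_2^2\le n+2C^2|M_t|$. The vector $y_{t+1}$ is the Euclidean projection of $y_t-\eta\nabla_t$ onto the box $\mathcal Y=\{y\in[0,1]^V:y=1\text{ on }X\}$. So for every $y^*\in\mathcal Y$,
\[
\|y_{t+1}-y^*\|_2^2\le\|y_t-y^*\|_2^2-2\eta\big(\Phi_t(y_t)-\Phi_t(y^*)\big)+\eta^2\|\nabla_t\|_2^2 .
\]
Sum over $t$, and use $\|y_0-y^*\|_2^2\le n$ and $\eta C^2=34$, to get
\[
\sum_t\big(\Phi_t(y_t)-34|M_t|\big)\le\sum_t\Phi_t(y^*)+\frac{68n}{\eps^2}+\frac{\eta Rn}2 .
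\]
Every edge of $M_t$ has gain more than $\eps$ at $y_t$, so $Cg_{y_t}(M_t)\ge68|M_t|$. Therefore
\begin{equation}\label{eq:regret}
\sum_t\big(|y_t|+g_{y_t}(N_t)+34|M_t|\big)\le\sum_t\Phi_t(y^*)+\frac{68n}{\eps^2}+\frac{\eta Rn}2 .
\end{equation}
This holds for every outcome of the randomness and every $y^*\in\mathcal Y$. In particular, $y^*$ may depend on the whole run.

We first bound the left side from below. Condition on the rounds before $t$, and let $\nu_t$ be the largest $g_{y_t}$-gain of a matching in $H_t$. An optimal matching of $G$ has weight at most $|y_t|$ plus its gain. Split its edges into those in $H_t$, those in $F_t$, and the rest. Their gains total at most $\nu_t$, $\mu(F_t)$ and $\eps n/2$, respectively. Thus
\[
\nu(G)\le|y_t|+\nu_t+\mu(F_t)+\eps n/2 .
\]
By Lemmas~\ref{lem:local} and~\ref{lem:kernel}, each term on the left of~\eqref{eq:regret} has expectation at least $\nu(G)-\frac52\eps n$.

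For the right side, take $y^*$ and $E^*$ from Lemma~\ref{lem:dual} applied to the final graph $H_R$. Raise $y^*$ to $1$ on $X$. This adds at most $|X|$ to $|y^*|$ and increases no gain. Each $N_t$ is a matching of $H_R$, so
\[
|y^*|+g_{y^*}(N_t)\le\nu(H_R)+\eps n+|X| .
\]
The $M_t$ are disjoint subsets of $H_R$, in which only edges of $E^*$ can have positive gain at $y^*$. Hence
\[
C\sum_tg_{y^*}(M_t)\le C|E^*|\le34n/\eps^2 .
\]
Substitute these bounds into~\eqref{eq:regret}, take expectations and divide by $R$. We obtain
\[
\nu(G)-\tfrac52\eps n\le\Ex[\nu(H_R)]+\eps n+|X|+\frac{102n}{\eps^2R}+\frac{\eta n}2 .
\]
By the choice of $R$ and $\eta$, this gives $\Ex[\nu(H_R)]\ge\nu(G)-|X|-5\eps n$. The last use of Lemma~\ref{lem:local} loses a further $\eps n$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:full}(a) and~\ref{thm:base}(a)]
With full neighborhood access, take $X=\emptyset$. In the base model, let $\Lambda$ be the largest degree among $1/\eps$ independent uniform vertices, and take $X=\{v:\deg(v)>\Lambda\}$. By symmetry, one more uniform vertex exceeds all of the sampled degrees with probability at most $\eps$. So $\Ex|X|\le\eps n$. Also $\Ex[\Lambda]\le d/\eps$, and a visit takes time $\Ot_\eps(1+\Lambda)$.

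Apply Theorem~\ref{thm:oracle} with $\gamma=1/2$, and query $1/\eps^2$ uniform vertices. Let $\widehat\nu$ be $n/2$ times the average weight returned, where an unmatched vertex counts as zero. Given $N$, this has mean $w(N)$ and standard deviation at most $\eps n$. Since $w(N)\le\nu(G)$ always,
\begin{equation}\label{eq:err}
\Ex\,|\widehat\nu-\nu(G)|\le8\eps n .
\end{equation}
There are $O_\eps(n^{1-\delta})$ visits in all. In the base model they take expected time $\Ot_\eps((1+d)n^{1-\delta})$. To finish, replace $\eps$ by $\eps/800$, apply Markov's inequality, and halve $\delta$ to absorb the logarithms.
\end{proof}

\subsection{When the matching is small}

We use the known device of hashing the vertices into about $\mu/\eps$ buckets (see~\cite{AKL16}). The point is that a visit to a bucket touches only that bucket's share of the input.

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Assume $\eps\le1/800$. Add isolated vertices so that $n$ is a power of two, and identify $V$ with the field of order $n$. We try the guesses $\kappa=n,n/2,\dots,1$ in turn.

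For a guess $\kappa$, let $b$ be the least power of two that is at least $\min(n,\kappa/\eps)$. Choose a uniformly random invertible affine map $\pi$ of the field. Put $v$ in the bucket named by the first $\log_2b$ bits of $\pi(v)$. Each bucket has $n/b$ members, which we can list by inverting $\pi$. Two given vertices share a bucket with probability at most $1/b$. Let $G_\kappa$ be the simple graph obtained by contracting the buckets.

We always have $\mu(G_\kappa)\le\mu$. Suppose $\kappa\ge\mu$, and fix a maximum matching of $G$. The expected number of colliding pairs among its endpoints is at most $2\mu^2/b$, and there are none if $b=n$. Each such pair spoils at most two edges. So $\Ex[\mu-\mu(G_\kappa)]\le4\eps\kappa$.

Run the estimator of~\eqref{eq:err} on $G_\kappa$ with parameter $\eps^2$. In the base model, define $\Lambda$ and $X$ using the \emph{volume} of a bucket, which is the sum of the degrees of its members in $G$. The bound on $\Ex|X|$ is unaffected, and $\Ex[\Lambda]=O_\eps(m/b)$. A visit takes time $\Ot_\eps(n/b+\Lambda)$, or $n/b$ full neighborhood queries. There are $O_\eps(b^{1-\delta})$ visits, where $\delta=2^{-O(1/\eps^6)}$ and $b\ge\kappa$. The expected cost is therefore $\Ot_\eps((m+n)/\kappa^\delta)$ time, or $O_\eps(n/\kappa^\delta)$ queries.

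For $\kappa\ge\mu$, the expected distance of the estimate from $\mu$ is at most $8\eps^2b+4\eps\kappa\le20\eps\kappa$. Let $\widehat\mu_\kappa$ be the median of $O(\log n)$ independent runs. With probability at least $1-1/(100n)$,
\[
|\widehat\mu_\kappa-\mu|\le100\eps\kappa\le\kappa/8\qquad\text{for all guesses }\kappa\ge\mu .
\]
Output the first $\widehat\mu_\kappa$ that is at least $\kappa/4$, or $0$ if there is none. On the event above, we stop no later than the guess in $[\mu,2\mu)$, and only at a guess with $\kappa\le8\mu$. So the error is at most $800\eps\mu$.

The costs of the guesses $\kappa\ge\mu$ form a geometric series with the claimed sum. Smaller guesses are reached with probability at most $1/(100n)$, so their expected cost is within the same bound. Rescaling $\eps$ completes the proof.
\end{proof}

\section{Estimating the maximum matching within a factor of two}

For a factor of two, no prices are needed and a single run of the killing process is enough.

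\begin{proof}[Proof of Theorem~\ref{thm:sqrt}(a)]
If $n<\eps^{-4}$, read the whole graph. Otherwise run Algorithm~\ref{alg:life} with unit weights, $\Sigma=\{0\}$, $H=\emptyset$ and $s=\lceil\sqrt n\rceil$. Then $F=G$, and after $s$ queries we know the killed set $Z$. Let $G'$ be the graph on $V$ formed by the edges that avoid $Z$. Let $M$ be the random greedy matching of $G'$, and put $Y=|Z|/2+|M|$.

The set $Z$ and the endpoints of $M$ form a vertex cover of size $2Y$. So $Y\ge\mu/2$.

For an upper bound, take $x$ from~\eqref{eq:x} and put $\bar x_e=\Ex[x_e]+\Pr[e\in M]$. By~\eqref{eq:moments}, $\sum_e\bar x_e=\Ex[Y]$. By Claim~\ref{clm:load}, the values $\bar x_e$ at a vertex $v$ sum to $\Pr[v\in Z]+\Pr[M\text{ covers }v]\le1$. Apply Lemma~\ref{lem:dual} to $G$. Using $1=y^*(u)+y^*(v)+g_{y^*}(uv)$ and $x_e\le p$, we get
\[
\Ex[Y]\le|y^*|+\Ex[g_{y^*}(M)]+p|E^*|\le\mu+\eps n+\frac{s}{2\eps}\le\mu+2\eps n .
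\]

It remains to estimate $\Ex[Y]$. A trial draws $Z$, an edge order and a uniform vertex $v$. It returns $n/2$ if $v$ lies in the vertex cover above, and $0$ otherwise. The average of $O(1/\eps^2)$ independent trials is within $\eps n$ of $\Ex[Y]$ with probability $0.99$.

Every edge of $G'$ has $x_e=p$. By~\eqref{eq:moments}, the expected average degree of $G'$ is thus at most $1/p\le\sqrt n$. A list of $G'$ costs one query. By Fact~\ref{fact:greedy}(b), a trial makes $O(\sqrt n\log n)$ queries in expectation. Finally, rescale $\eps$.
\end{proof}

\section{Lower Bounds}

We start with the bounds for arbitrary accuracy. The next fact is the main theorem of BRR, together with the features of their input distribution that we use.

\begin{fact}[{\cite[Theorem 1 and Sections 4--5]{BRR24}}]\label{fact:brr}
For every $\beta>0$ there is an $\eps_0>0$ such that, for infinitely many $n$, there are two distributions on $n$-vertex graphs that take $\Omega(n^{2-\beta})$ queries to $\NBR$ to distinguish. Each graph consists of a \emph{core} on $n_0=\Theta(n)$ vertices and some \emph{dummy} vertices, with the following properties.
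\begin{enumerate}\setlength\itemsep{0em}
\item[(i)] The graph induced on the core has degrees at most $n^\beta$.
\item[(ii)] Its matching number is $n_0/2$ in the first distribution and at most $n_0/2-\eps_0n$ in the second.
\item[(iii)] Dummy vertices can be recognized by their degrees, and all core vertices have the same known number of dummy neighbors.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorems~\ref{thm:full}(b) and~\ref{thm:base}(b)]
Let $\beta=\min(a,\zeta)/2$, where we take $a=1$ for Theorem~\ref{thm:full}(b). Given a graph from Fact~\ref{fact:brr}, find all its degrees by binary search, using $O(n\log n)$ queries. This identifies the core and all degrees inside it. Afterwards, any adjacency list of the core can be read with $O(n)$ queries. So can a uniform edge of the core, since its degrees are known.

Thus $Q$ full neighborhood or random edge queries on the core cost $O(n\log n+Qn)$ queries. By (ii), an estimate with error $\eps_0n/10$ distinguishes the two distributions. Hence $Q=\Omega(n^{1-\beta})$, which proves Theorem~\ref{thm:full}(b).

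For the base model, we pad the core to the required density, following the idea of~\cite{PR07}. Let $G'$ consist of the core and a set $W$ of $\lceil\eps_0n/3\rceil$ new vertices. Join each core vertex to $D=\lceil\eps_0n^a/3\rceil$ vertices of $W$, assigned in a fixed cyclic order. Then $G'$ has $\Theta(n)$ vertices, $\Theta(n^{1+a})$ edges and degrees $O(n^a)$. The padding raises the matching number by at most $|W|$. So an estimate of $\mu(G')$ with $\eps=\eps_0/10$ still distinguishes the two distributions. Order each adjacency list of $G'$ uniformly at random.

We simulate an algorithm that makes $Q$ queries to $G'$. All degrees are known, so $\RE$ is a $\NBR$ query at a uniformly random position. Only a position that holds a core edge requires access to the input. When one is first hit in the list of $v$, we read the entire core list of $v$.

Consider a list with no hit so far and fewer than $D/2$ positions seen. A new position in it is a hit with probability at most $2n^\beta/D$. At most $2Q/D$ lists ever have $D/2$ positions seen. So we read $O(Qn^\beta/D)$ core lists in expectation, and the simulation makes $O(n\log n+Qn^{1+\beta-a})$ queries in expectation. Markov's inequality and Fact~\ref{fact:brr} give $Q=\Omega(n^{1+a-2\beta})$, which is $\Omega(m/n^\zeta)$.
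\end{proof}

The bound for constant factors has a direct proof. A sparse matching is hidden among about $\sqrt n$ irrelevant edges per vertex.

\begin{proof}[Proof of Theorem~\ref{thm:sqrt}(b)]
Let $\rho=n^{-1/2}$. For $b\in\{0,1\}$, define a distribution $\mathcal D_b$ as follows. Each vertex is independently a \emph{hub} with probability $\alpha$, and is \emph{ordinary} otherwise. Given these types, edges appear independently. A pair containing a hub is an edge with probability $\rho$, and a pair of ordinary vertices is an edge with probability $b/n$. Lists are returned in sorted order.

The following statements hold with probability $1-o(1)$. There are at most $2\alpha n$ hubs, so $\mu\le2\alpha n$ under $\mathcal D_0$. Under $\mathcal D_1$, Chebyshev's inequality shows that the graph on the ordinary vertices has at least $(0.48e^{-2}-o(1))n>n/20$ isolated edges. Under both distributions, $\Delta\le2\sqrt n$ and $d\ge\alpha\sqrt n$. So rejection sampling simulates $\RE$ with $O(1/\alpha)$ expected neighborhood queries, and we may disregard random edges.

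Consider a deterministic algorithm that queries $q\le\sqrt n/2$ distinct vertices. We also tell it the type of each queried vertex. We show that each query adds $O_\alpha(\rho)$ to the relative entropy of the transcript under $\mathcal D_0$ with respect to $\mathcal D_1$.

Fix a history that is possible under $\mathcal D_0$, in which $j$ ordinary vertices have been queried. Under either distribution, the types of the unqueried vertices are conditionally independent. Suppose an unqueried vertex is adjacent to exactly $k$ of those $j$ vertices. Its odds of being ordinary are
\[
o_b=\frac{1-\alpha}{\alpha}\,(b\rho)^k\Big(\frac{1-b/n}{1-\rho}\Big)^{j-k},
\]
where $0^0=1$. Since $(1-\rho)^j\ge1/2$, we have $o_b\le2/\alpha$. If $k=0$, then $1-\rho\le o_1/o_0\le1$. If $k\ge1$, then $o_0=0$ and $o_1\le2\rho/\alpha$. In both cases, the probability $h_b=1/(1+o_b)$ of being a hub satisfies
\[
h_b\ge\alpha/3\qquad\text{and}\qquad|h_1-h_0|\le2\rho/\alpha .
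\]

Now let $v$ be the next query. By these estimates, each type of $v$ that is possible under $\mathcal D_0$ is at least $1-O_\alpha(\rho)$ times as likely under $\mathcal D_1$. So revealing the type contributes $O_\alpha(\rho)$.

If $v$ is a hub, its new edges have the same distribution in both cases. If $v$ is ordinary, each other unqueried vertex is independently a neighbor with probability $r_b=h_b\rho+(1-h_b)b/n$, where $h_b$ refers to that vertex. Here $|r_1-r_0|=O_\alpha(1/n)$ and $\alpha\rho/3\le r_1\le\rho$. Each such pair contributes at most
\[
\frac{(r_1-r_0)^2}{r_1(1-r_1)}=O_\alpha\Big(\frac1{n^2\rho}\Big),
\]
and all of them together contribute $O_\alpha(\rho)$.

By the chain rule, the total relative entropy is $O_\alpha(q/\sqrt n)$. Pinsker's inequality shows that distinguishing the two distributions needs $q=\Omega_\alpha(\sqrt n)$.
\end{proof}

\appendix
\section{A subroutine from earlier work: local improvements in bounded degree}\label{app:local}

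\begin{proof}[Proof of Lemma~\ref{lem:local}]
Discard the edges of nonpositive weight, and write $w$ for the remaining weights. A \emph{patch} is a connected set of at most $4/\eps$ vertices. Each patch meets $O_{R,\eps}(1)$ other patches.

Start with $N=\emptyset$ and repeat the following step. Mark each patch independently with probability $1/2$. Select the marked patches that meet no other marked patch. In each selected patch that no edge of $N$ leaves, replace $N$ by a maximum weight matching of the patch. The result is a matching, and no patch loses weight. Each patch is selected with probability at least some $c=c(R,\eps)>0$.

Let $N^*$ be an optimal matching. The components of $N\triangle N^*$ are alternating paths and cycles. Walk along each component and delete every $(1/\eps)$th edge of $N^*$. This deletes weight at most $\eps n/2$. What remains is a collection of disjoint patches, and no edge of $N$ leaves any of them. The improvements available in these patches are nonnegative and sum to at least $\nu(H)-\eps n/2-w(N)$.

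Therefore one step replaces the quantity $\nu(H)-\eps n/2-\Ex[w(N)]$ by at most $1-c$ times its value. Initially it is at most $n/2$, so after $\lceil c^{-1}\ln(1/\eps)\rceil$ steps it is at most $\eps n/2$. Finally, the edge of $N$ at a vertex depends only on the weights and marks within distance $O_{R,\eps}(1)$. The oracle simulates the process on that ball.
\end{proof}

\end{document}
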